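\documentclass[12pt,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Lthm}{Theorem}
\renewcommand{\theLthm}{\Alph{Lthm}}
\theoremstyle{definition}
\newtheorem{setup}[thm]{Set-up}
\newtheorem{construction}[thm]{Construction}
\newtheorem*{remark*}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
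\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ptop}{\pi_1^{\mathrm{top}}}
\newcommand{\palg}{\pi_1^{\mathrm{alg}}}
\newcommand{\ptemp}{\pi_1^{\mathrm{temp}}}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}

\title[Fundamental groups of Berkovich surfaces]{Fundamental groups of Berkovich surfaces and residual finiteness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the fundamental groups of a smooth projective variety over a non-archimedean field need not be residually finite. For every prime $p\geq 5$, we construct a smooth projective surface over $\C_p$ whose tempered fundamental group does not inject into its algebraic fundamental group, and whose Berkovich space has a non-residually finite fundamental group. By a theorem of Andr\'e, this cannot happen for curves.

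In characteristic $p$, we construct a smooth projective surface whose Berkovich fundamental group contains every finitely presented group.
\end{abstract}

\maketitle

\section*{Introduction}

An algebraic variety over a valued field has two kinds of coverings: the finite \'etale ones, which are algebraic, and the topological ones, which depend on the absolute value. Over the complex numbers, Serre asked whether the first kind always detects the second, that is, whether the fundamental group of a smooth projective variety is residually finite. Toledo \cite{Toledo} showed that the answer is no. In this paper we answer the corresponding question over $\C_p$ for $p\geq 5$, and over non-archimedean fields of positive characteristic.

To be more precise, let $X$ be a smooth connected variety over an algebraically closed field $K$ which is complete for a nontrivial non-archimedean absolute value. Its Berkovich space $X^{\an}$ is locally contractible \cite{Ber99} and has the homotopy type of a finite complex \cite{HL}. We write $\ptop(X)$ for its fundamental group. For $K=\C_p$, Andr\'e \cite{AndreDuke,AndreBook} introduced the \emph{tempered fundamental group} $\ptemp(X)$ as the $p$-adic counterpart of the fundamental group of a complex manifold. It classifies the \'etale coverings which become topological after a finite \'etale base change, and it comes with functorial homomorphisms
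\[ \ptop(X)\twoheadleftarrow \ptemp(X)\longrightarrow \palg(X). \]
The second map is the profinite completion. Andr\'e proved that it is injective when $X$ is a curve \cite[\S 4.5]{AndreDuke}, \cite[III.2.1.6]{AndreBook}. As far as we know, it has remained open whether this holds in higher dimension, and also whether $\ptop(X)$ is always residually finite. Our first result shows that both statements fail for surfaces.

\begin{Lthm}\label{thm:padic}
Let $p\geq 5$. There are a smooth connected projective surface $S$ over $\C_p$ and an element of $\ptemp(S)$ whose image in $\palg(S)$ is trivial and whose image in $\ptop(S)$ is nontrivial. In particular, $\ptemp(S)\to\palg(S)$ is not injective and $\ptop(S)$ is not residually finite.
\end{Lthm}

The proof compares two properties of the Hodge bundle $\omega$ on the moduli space of abelian fourfolds. By a theorem of Deligne, $\omega$ has no $(p-1)$-th root on any finite \'etale covering. On the other hand, we show that it has such a root on an infinite topological covering of the supersingular tube. We find a projective surface inside this tube which carries the whole fundamental group of the moduli space, and we then turn the ambiguity of the root into a loop.

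In characteristic $p$, the topological fundamental group can be much wilder.

\begin{Lthm}\label{thm:universal}
Suppose that $K$ has characteristic $p>0$. There is a smooth connected projective surface $Y$ over $K$ such that every finitely presented group embeds in $\ptop(Y)$. In particular, $\ptop(Y)$ is not residually finite and has unsolvable word problem.
\end{Lthm}

We deduce this from a general construction. Consider a connected linear algebraic group $\bG$ over $\F_p$ with connected subgroups $\bG_1,\dots,\bG_N$ and $\bG_{ij}\supseteq \bG_i,\bG_j$, subject to the generation conditions of Set-up \ref{setup:charp}. For a power $q$ of $p$, let $\Gamma$ be the amalgam of the finite groups $\bG_{ij}(\F_q)$ along the $\bG_i(\F_q)$, and let $\Gamma_0$ be the kernel of $\Gamma\to\bG(\F_q)$.

\begin{Lthm}\label{thm:amalgam}
Suppose that $K$ has characteristic $p>0$, and let $q=r^N$ where $r$ is a sufficiently large power of $p$. Then $\Gamma_0$ is a retract of $\ptop(Y)$ for some smooth connected projective surface $Y$ over $K$.
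\end{Lthm}

For example, the root groups $U_{12},U_{23},U_{31}$ of $\SL_3$ give a subgroup of finite index in the Kac--Moody--Steinberg group of type $\widetilde A_2$.

Let us place these results among earlier work. The familiar examples of $\ptop(X)$ are linear, hence residually finite: free groups for curves, free abelian groups for abelian varieties, and lattices in $p$-adic projective linear groups for Mustafin's varieties \cite{Mustafin}. The basic properties of $\ptemp$ in higher dimension are due to Andr\'e and Lepage \cite{Lepage}. Kapovich and Koll\'ar \cite{KK} showed that every finitely presented group comes from the dual complex of a singular projective surface. Degenerations of smooth varieties are more constrained: Cartwright \cite{Cartwright} proved that the dual complex of a semistable degeneration of surfaces is never homeomorphic to a hyperbolic surface. Over $\C$, Toledo's example was followed by those of Catanese--Koll\'ar and Nori \cite{CK}, which use central extensions of arithmetic groups, and recently Hu and Wu \cite{HW} found surfaces with infinite fundamental group and trivial \'etale fundamental group. These complex examples do not provide topological coverings of a Berkovich space, since an infinite covering of $X(\C)$ has no counterpart for $X^{\an}$.

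\begin{remark*}
We indicate which ideas are borrowed and what is not proved here.
\begin{enumerate}
\item[(I)] Realizing a finite central extension by a complete intersection in a quotient of a projective bundle is the method of \cite{CK}, going back to Godeaux and Serre. The successive cutting by generalized Hasse invariants is taken from Boxer \cite{Boxer} and Goldring--Koskivirta \cite{GK}, and the determinant line bundle from Bhatt--Scholze \cite{BS}. What we add is the use of these tools to split the extension on a topological covering, and the choice of equations in \S\ref{sec:hypersurfaces}, which makes the resulting covering topological rather than merely \'etale.
\item[(II)] The contraction argument of Lemma \ref{lem:comparison} is of the kind used to uniformize families of $t$-motives \cite{BH}. The calculation with transpositions in \S\ref{sec:universal} is close to that of Rowen--Teicher--Vishne \cite{RTV}.
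\item[(III)] We do not treat $\C_2$, $\C_3$, or residue characteristic zero. Theorems \ref{thm:universal} and \ref{thm:amalgam} concern $\ptop$ only, and we do not compute the whole group $\ptop$ in any of our examples.
\end{enumerate}
\end{remark*}

\subsubsection*{Structure of the paper}
The two sections are independent. In \S\ref{sec:padic} we prove Theorem \ref{thm:padic}. After recalling the results that we use, we construct a surface with supersingular reduction, a root of $\omega$ on a covering of it, and a threefold fibred over it. In \S\ref{sec:charp} we prove Theorem \ref{thm:amalgam} using Lang torsors over the complement of a line arrangement, and deduce Theorem \ref{thm:universal}.

\section{Supersingular reduction and the tempered fundamental group}\label{sec:padic}

\begin{setup}
Let $p\geq5$, $m=p-1$, $k=\overline{\F}_p$, $W=W(k)\subseteq\C_p$ and $\mu=\mu_m(W)$. We fix an isomorphism $\C_p\cong\C$ and use it to form complex points. Let $\cA$ be the moduli scheme over $W$ of principally polarized abelian fourfolds with a symplectic level structure of level at least $3$ and prime to $p$. It is smooth of relative dimension $10$. Let $\cA^*$ be its minimal compactification, and let $\omega$ be the Hodge line bundle, which is ample on $\cA^*$. A \emph{root} on a scheme over $\cA$ is a line bundle $M$ with an isomorphism $M^{m}\cong\omega$.
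\end{setup}

\subsection{Known results}

\begin{thm}[{Goresky--MacPherson \cite[II.1.2, II.5.1]{GM}}]\label{thm:GM}
Let $U\subseteq\bP^n$ be a smooth connected locally closed complex subvariety, and let $U'$ be its intersection with a general linear subspace. If $\dim U'\geq2$, then $U'$ is smooth and connected and $\pi_1(U')\to\pi_1(U)$ is an isomorphism.
\end{thm}

For a subgroup $\Lambda\subseteq\Sp_8(\Z)$, let $\Lambda^{(m)}$ be its preimage in the connected $m$-fold covering of $\Sp_8(\R)$. It is a central extension of $\Lambda$ by $\mu$.

\begin{thm}[Deligne \cite{Deligne}]\label{thm:Deligne}
If $\Lambda$ has finite index in $\Sp_8(\Z)$, then every subgroup of finite index in $\Lambda^{(m)}$ contains the squares of $\mu$.
\end{thm}

Let $S_i\subseteq\cA^*_k$ be the reduced union of the closed Ekedahl--Oort strata of codimension $i$.

\begin{thm}[{Boxer \cite[\S\S1.4--1.6]{Boxer}; see also \cite{GK}}]\label{thm:Boxer}
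Some positive power of $\omega$ has a section on $S_i$ whose zero set is $S_{i+1}$.
\end{thm}

The stratum with elementary sequence $\varphi$ has dimension $\sum_i\varphi(i)$, and for fourfolds it is supersingular if $\varphi(2)=0$ \cite{Oort}, \cite[Theorem 4.8]{CO}. Thus $S_8$ is the closure of the stratum $(0,0,1,1)$. It has dimension $2$, lies in the supersingular locus, and does not meet the boundary, whose points have positive $p$-rank.

\begin{thm}[{Rapoport--Zink \cite[2.32, 6.23, 6.30]{RZ}}]\label{thm:RZ}
The reduced supersingular locus of $\cA_k$ is a finite disjoint union of quotients $\Gamma\backslash\cM$. Here $\cM$ is a scheme locally of finite type over $k$ with projective irreducible components, $\Gamma$ is a $p$-arithmetic, hence residually finite, group, and $\cM\to\Gamma\backslash\cM$ is an \'etale $\Gamma$-torsor. Over $\cM$, the universal $p$-divisible group is quasi-isogenous to a constant one.
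\end{thm}

Finally, let $T$ be a perfect scheme. By a \emph{lattice} in a vector bundle over $W(\cO_T)[1/p]$ we mean a locally free $W(\cO_T)$-submodule which spans it.

\begin{thm}[{Bhatt--Scholze \cite[\S5]{BS}}]\label{thm:BS}
To two lattices $D_1,D_2$ in the same bundle one can attach a line bundle $[D_1:D_2]$ on $T$, functorially for isomorphisms and base change, in such a way that $[D_1:D_2]\otimes[D_2:D_3]\cong[D_1:D_3]$. If $pD_1\subseteq D_2\subseteq D_1$ and $D_1/D_2$ is a vector bundle on $T$, then $[D_1:D_2]\cong\det(D_1/D_2)$.
\end{thm}

This is the determinant of $D_1/p^aD_2$ divided by that of $D_2/p^aD_2$, where $a\gg0$ is chosen locally on $T$. All the isomorphisms are canonical, so $T$ need not be quasi-compact.

\subsection{A surface with supersingular reduction}

\begin{prop}\label{prop:surface}
There are a projective $W$-scheme $\cX$ with a finite morphism to $\cA$, a group $\Gamma$, and a $\Gamma$-torsor $\widetilde X_0\to X_0:=(\cX_k)_{\red}$ with the following properties.
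\begin{enumerate}
\item[(i)] $\dim X_0=2$, and $\cX_{\C_p}$ is a smooth surface. For each connected component $X$ of $\cX_{\C_p}$, the monodromy $\pi_1(X(\C))\to\Sp_8(\Z)$ is injective with image of finite index.
\item[(ii)] The torsor is Zariski locally trivial, and every irreducible component of $\widetilde X_0$ maps isomorphically onto an irreducible component of $X_0$.
\item[(iii)] Over $\widetilde X_0$, the universal $p$-divisible group is quasi-isogenous to a constant one.
\end{enumerate}
\end{prop}

\begin{proof}
By Serre vanishing, suitable powers of the sections of Theorem \ref{thm:Boxer} for $i=0,\dots,7$ extend to sections $h_0,\dots,h_7$ of one very ample power $\omega^a$ on $\cA^*$. Their common zero set in $\cA^*_k$ is $S_8$. This remains true if we change the $h_i$ by elements of $pH^0(\cA^*,\omega^a)$, and such changes sweep out a Zariski dense subset of $H^0(\cA^*_{\C_p},\omega^a)^8$. So we may assume that the $h_i$ are general over $\C_p$.

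Let $\cX$ be their zero scheme. It is projective and its special fibre misses the boundary, so $\cX\subseteq\cA$. Theorem \ref{thm:GM} gives (i). Being an intersection of eight ample divisors in $\cA_k^*$, the scheme $X_0=S_8$ is connected. It therefore lies in one quotient $\Gamma\backslash\cM$, and we let $\widetilde X_0$ be its preimage in $\cM$. This gives (iii).

It remains to arrange (ii). The irreducible components of $\widetilde X_0$ are projective and fall into finitely many $\Gamma$-orbits, and each of them meets finitely many others. For two components $B,B'$, the scheme $B\times_{X_0}B'=\coprod_{\gamma}(\gamma B\cap B')$ is of finite type, so only finitely many of its terms are nonempty. Since $\Gamma$ is residually finite, it has a normal subgroup $\Gamma'$ of finite index such that
\begin{equation}\label{eq:separate}
B\cap B'\neq\varnothing,\quad \gamma\in\Gamma'\setminus\{1\}\quad\Longrightarrow\quad \gamma B\cap B'=\varnothing.
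\end{equation}
The finite \'etale covering $\widetilde X_0/\Gamma'\to X_0$ lifts to a finite \'etale covering of $\cX$. Replace $\cX$ by this covering and $\Gamma$ by $\Gamma'$. Properties (i) and (iii) persist.

By \eqref{eq:separate} with $B=B'$, each component maps to $X_0$ by a proper unramified injection, hence by a closed immersion. Given a point of $\widetilde X_0$, remove the components which do not contain it. By \eqref{eq:separate}, the remaining open set is disjoint from all its translates, so it defines a Zariski local section.
\end{proof}

From now on we fix $\cX$ and a component $X$ of $\cX_{\C_p}$, and we identify $\pi_1(X(\C))$ with its image $\Lambda\subseteq\Sp_8(\Z)$. Let $\mathfrak X'$ be the $\Gamma$-torsor over the $p$-adic completion of $\cX$ which lifts $\widetilde X_0$.

\subsection{A root of the Hodge bundle}

\begin{prop}\label{prop:root}
There is a root on $\mathfrak X'$.
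\end{prop}

\begin{proof}
Since $m$ is prime to $p$, the roots of $\omega$ form a $\mu$-gerbe on the \'etale site, which is unchanged by nilpotent thickenings and by perfection. So it suffices to find a root on the perfection $T$ of $\widetilde X_0$.

Let $D$ be the first crystalline cohomology of the universal abelian scheme over $T$. It is a vector bundle over $W(\cO_T)$ with an injective Frobenius map $F\colon\Fr^*D\to D$. The cokernel of $F$ is the Frobenius pullback of the Hodge bundle, so
\[ [D:F(\Fr^*D)]\cong\omega^p. \]
By Proposition \ref{prop:surface}(iii), the pair $(D[1/p],F)$ is pulled back from $k$. Let $E\subseteq D[1/p]$ be a lattice pulled back from $k$, and put $\delta=[D:E]$. The line bundle $[E:F(\Fr^*E)]$ is pulled back from $k$, hence trivial, and
\[ [F(\Fr^*D):F(\Fr^*E)]\cong\Fr^*\delta\cong\delta^p. \]
Theorem \ref{thm:BS} now gives $\omega^p\cong\delta\otimes\delta^{-p}$. Therefore $\omega\cong(\delta\otimes\omega)^{1-p}$, and $(\delta\otimes\omega)^{-1}$ is a root.
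\end{proof}

\subsection{A quotient of a projective bundle}

Let $J$ be the set of pairs $(B,M)$, where $B$ is an irreducible component of $X_0$ and $M$ is an isomorphism class of roots on $B$. It is finite because $H^1_{\text{\'et}}(B,\mu)$ is finite, and it is nonempty by Propositions \ref{prop:surface}(ii) and \ref{prop:root}. Fix an integer $n\geq4$ with $2n-2\geq4|J|$, and let $V=W^n$.

\begin{construction}
Set
\[ \cP=\Proj_{\cX}\bigoplus_{e\geq0}\ \bigoplus_{i=0}^{e}\Sym^{(e-i)m}V\otimes\Sym^{im}V\otimes\omega^{i}. \]
The algebra is generated in degree $e=1$. Suppose that $M$ is a root on a scheme $B$ over $\cX$, and put
\[ P(M)=\Proj_B\Sym\big(V\otimes\cO_B\oplus V\otimes M\big), \]
with $\mu$ acting by scalars on the second summand. Taking invariants shows that $P(M)/\mu=\cP\times_{\cX}B$. The action is free outside the two subbundles defined by the summands. Their images define a closed subset of $\cP$ of relative dimension $n-1$, whose complement we call $\cP^\circ$. Thus $\cP^\circ$ is smooth over $\cX$ of relative dimension $2n-1$, and its preimage $P(M)^\circ$ is an \'etale $\mu$-torsor over $\cP^\circ\times_{\cX}B$.

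Choose $b$ such that $\cL=\cO_{\cP}(1)\otimes\omega^b$ is ample. Its pullback to $P(M)$ is the $m$-th power of the $\mu$-linearized line bundle $\cL_M=\cO(1)\otimes M^b$. So a section $s$ of $\cL_M^e$ has a norm
\[ \Nm(s)=\prod_{\zeta\in\mu}\zeta^*s\in H^0(\cP\times_{\cX}B,\cL^e). \]
\end{construction}

Write $\cP_X^\circ$ for the restriction of $\cP^\circ$ to $X$.

\begin{lemma}\label{lem:pi1P}
We have $\pi_1(\cP^\circ_X(\C))\cong\Lambda^{(m)}$. The fundamental group of a fibre over $X$ is $\mu$, and it maps isomorphically onto the central subgroup $\mu\subseteq\Lambda^{(m)}$.
\end{lemma}

\begin{proof}
A fibre of $P(M)^\circ$ is the complement in $\bP^{2n-1}$ of two linear subspaces of codimension $n\geq2$, so it is simply connected. Hence a fibre of $\cP^\circ$ has fundamental group $\mu$.

Let $\cH$ be the Siegel upper half space. The $m$-fold covering of $\Sp_8(\R)$ consists of symplectic matrices together with an $m$-th root of the automorphy factor $\det(c\tau+d)$. So $\omega$ has a $\Lambda^{(m)}$-equivariant root $M$ on $\cH$, on which $\mu$ acts by scalars. The space $P(M)^\circ$ over $\cH$ is simply connected, and $\Lambda^{(m)}$ acts freely on it with quotient the bundle $\cP^\circ$ over $\Lambda\backslash\cH$. This proves the lemma with $\Lambda\backslash\cH$ in place of $X(\C)$. The map $X(\C)\to\Lambda\backslash\cH$ is an isomorphism on $\pi_1$, and we conclude by comparing the homotopy sequences of the two fibrations.
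\end{proof}

\subsection{Hypersurfaces with reducible reduction}\label{sec:hypersurfaces}

We now cut $\cP$ by $c=2n-2$ hypersurfaces. Assign to every $a\in\{1,\dots,c\}$ a \emph{type} in $J$, in such a way that each type occurs at least four times. Choose $e$ so large that $\cL^e$ is very ample and, for every $(B,M)\in J$, the following hold, where $\cP_B=\cP\times_{\cX}B$:
\begin{itemize}
\item $\cL_M^e$ is very ample on $P(M)$;
\item the map $H^0(\cP,\cL^e)\to H^0(\cP_B,\cL^e)$ is surjective, and its kernel generates $\cL^e$ outside $\cP_B$.
\end{itemize}

\begin{lemma}\label{lem:equations}
There are sections $f_1,\dots,f_c\in H^0(\cP,\cL^e)$, and for each $a$ of type $(B,M)$ a section $s_a\in H^0(P(M),\cL_M^e)$ with $f_a|_{\cP_B}=\Nm(s_a)$, such that the zero scheme $\cZ$ of the $f_a$ has the following properties.
\begin{enumerate}
\item[(a)] $\cZ\subseteq\cP^\circ$.
\item[(b)] Let $(B,M)\in J$ and let $y$ be a closed point of $\cZ_k$ over $B$. Then for some $a$ of type $(B,M)$, the section $s_a$ vanishes at exactly one of the $m$ points of $P(M)$ above $y$.
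\item[(c)] The part $Z$ of $\cZ_{\C_p}$ lying over $X$ is a smooth connected projective threefold, and $\pi_1(Z(\C))\to\pi_1(\cP_X^\circ(\C))$ is an isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
For $a$ of type $(B,M)$, let $Q_a$ be the variety of pairs
\[ (s,f)\in H^0(P(M),\cL_M^e)\times\big(H^0(\cP,\cL^e)\otimes k\big),\qquad f|_{\cP_B}=\Nm(s). \]
It is an affine space bundle over the first factor, hence irreducible. We claim that a general point of $Q=\prod_aQ_a$ satisfies (a) and (b) on the special fibre.

Fix a closed point $y\in\cP_k$. The condition $f(y)=0$ has codimension at least one in $Q_a$. Indeed, if $y$ lies over $B$, there is a section $s$ which vanishes at no point above $y$; otherwise we use the second property of $e$. So the condition $y\in\cZ_k$ has codimension at least $c$ in $Q$. Since $\cP_k\setminus\cP^\circ$ has dimension $n+1<c$, a general point of $Q$ satisfies $\cZ_k\subseteq\cP^\circ$.

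Now let $y\in\cP^\circ_k$ lie over $B$. If $y\in\cZ_k$ and (b) fails for $y$ and $(B,M)$, then every $s_a$ of type $(B,M)$ vanishes at two or more points above $y$. As $\cL_M^e$ separates points, this has codimension at least two in $Q_a$. At least four indices have this type, so the total codimension in $Q$ is at least $c+4=2n+2$. This exceeds $\dim\cP_k=2n+1$, which proves the claim.

Choose such a point of $Q$ and lift the $f_a$ to $W$. Since $\cZ$ is proper over $W$, (a) holds. The possible lifts are Zariski dense in $H^0(\cP_{\C_p},\cL^e)^c$, so we can choose them to be general. Then (c) follows from Theorem \ref{thm:GM}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:padic}}

Let $M$ be a root on $\mathfrak X'$, as in Proposition \ref{prop:root}. Let $\mathfrak Z'$ be the pullback of $\cZ$ to $\mathfrak X'$, and let $\mathfrak Z''$ be its preimage in $P(M)$. By Lemma \ref{lem:equations}(a), $\mathfrak Z''\to\mathfrak Z'$ is a finite \'etale $\mu$-torsor. Taking generic fibres over $\C_p$ and restricting to $Z^{\an}$, we obtain maps of Berkovich spaces
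\[ Z''\longrightarrow Z'\longrightarrow Z^{\an}. \]

\begin{prop}\label{prop:topological}
The group $\mu$ acts freely on the points of $Z''$, and $Z''\to Z^{\an}$ is a topological covering.
\end{prop}

\begin{proof}
Suppose that $\zeta\in\mu\setminus\{1\}$ fixes a point of $Z''$. The reduction of this point is a point of the special fibre of $\mathfrak Z''$ fixed by $\zeta$. Its closure $R$ is irreducible and $\zeta$-stable, and lies over an irreducible component of $\widetilde X_0$. By Proposition \ref{prop:surface}(ii), this component and the restriction of $M$ to it define an element $(B,M_B)\in J$, and we may view $R$ as a subvariety of $P(M_B)$.

Let $a$ have type $(B,M_B)$. Then $\Nm(s_a)$ vanishes on $R$. Since $R$ is irreducible, $\xi^*s_a$ vanishes on $R$ for some $\xi\in\mu$. So for any closed point $y''\in R$, the section $s_a$ vanishes at the two distinct points $\xi y''$ and $\xi\zeta y''$. This holds for every $a$ of the given type, contradicting Lemma \ref{lem:equations}(b).

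Hence $Z''\to Z'$, which is the quotient by $\mu$, is a topological covering. By Proposition \ref{prop:surface}(ii), the torsor $Z'\to Z^{\an}$ is trivial over each of finitely many compact analytic domains which cover $Z^{\an}$, with locally constant transition functions. So it is a topological covering too. Since $Z^{\an}$ is locally contractible, so is the composite map.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:padic}]
\textbf{Step 1: a curve.} The fibre of $Z$ over a point $x\in X(\C_p)$ is cut out by $2n-2$ hypersurfaces in $\bP^{2n-1}/\mu$, so it is nonempty. For general $x$ it is a smooth curve $C$. Its preimage $\widetilde C\subseteq\bP^{2n-1}$ is an intersection of $2n-2$ hypersurfaces, hence connected. Thus $\widetilde C\to C$ is a connected \'etale $\mu$-torsor.

The preimage of $C^{\an}$ in $Z''$ is a disjoint union of copies of $\widetilde C^{\an}$, one for each lift of $x$ to the generic fibre of $\mathfrak X'$. By Proposition \ref{prop:topological}, $\widetilde C^{\an}\to C^{\an}$ is a topological covering. It therefore defines a surjection $\ptemp(C)\to\mu$ which factors through both $\ptop(C)$ and $\palg(C)$. Since $m\geq4$, we can choose $\gamma\in\ptemp(C)$ mapping to a nontrivial square in $\mu$.

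\textbf{Step 2: the images of $\gamma$ in $Z$.} The element $\gamma$ acts nontrivially on a fibre of the covering $Z''\to Z^{\an}$. So its image in $\ptop(Z)$ is nontrivial.

By Lemmas \ref{lem:pi1P} and \ref{lem:equations}(c), we have $\pi_1(Z(\C))=\Lambda^{(m)}$. The inclusion of $C$ in $\cP_X^\circ$ factors through the fibre over $x$. Hence $\pi_1(C(\C))\to\Lambda^{(m)}$ is the map to $\mu$ defined by $\widetilde C$, followed by the inclusion of the central $\mu$. Now $\palg(Z)$ is the profinite completion of $\Lambda^{(m)}$, in which the squares of $\mu$ die by Theorem \ref{thm:Deligne}. So the image of $\gamma$ in $\palg(Z)$ is trivial.

\textbf{Step 3: a surface.} Since $2\dim C<\dim Z$, there is a smooth ample divisor $S\subseteq Z$ containing $C$ \cite{KA}. By the Lefschetz theorem, $S$ is connected and $\palg(S)\cong\palg(Z)$. So the image of $\gamma$ in $\ptemp(S)$ is trivial in $\palg(S)$. It is nontrivial in $\ptop(S)$, because it is nontrivial in $\ptop(Z)$.

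Finally, every finite topological covering of $S^{\an}$ comes from a finite \'etale covering of $S$, by GAGA. So the image of $\gamma$ lies in every subgroup of finite index of $\ptop(S)$, and this group is not residually finite.
\end{proof}

\section{Amalgams of finite groups in characteristic $p$}\label{sec:charp}

\begin{setup}\label{setup:charp}
The field $K$ has characteristic $p$, so it contains $k=\overline{\F}_p$. Fix $t\in K$ with $0<|t|<1$, and normalize the valuation $v$ by $v(t)=1$.

Let $N\geq3$, let $I=\{1,\dots,N\}$, and let $\cQ$ be the poset of subsets of $I$ with at most two elements. Let $\bG\subseteq\mathrm{GL}_n$ be a connected algebraic group over $\F_p$. Let $\bG_\sigma$, for $\sigma\in\cQ$, be connected closed subgroups over $\F_p$, with $\bG_\varnothing=1$ and $\bG_\sigma\subseteq\bG_\tau$ for $\sigma\subseteq\tau$. Each $\bG_i$ is equipped with finitely many closed subgroups isomorphic to $\bG_a$ over $\F_p$. We write $G=\bG(\F_q)$ and $G_\sigma=\bG_\sigma(\F_q)$, and we assume that for every power $q$ of $p$:
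\begin{itemize}
\item $G_i$ is generated by the $\F_q$-points of its additive subgroups;
\item $G_{ij}$ is generated by $G_i$ and $G_j$;
\item $G$ is generated by $G_1,\dots,G_N$.
\end{itemize}
We take $q=r^N$ for a power $r$ of $p$, and we put $\Gamma=\varinjlim_{\cQ}G_\sigma$ and $\Gamma_0=\ker(\Gamma\to G)$.
\end{setup}

\subsection{The coset poset}

Let $\cC$ be the set of pairs $(\sigma,gG_\sigma)$ with $\sigma\in\cQ$ and $g\in G$, ordered by inclusion in both entries. We call $\sigma$ the \emph{type} of the pair. The geometric realization $|\cC|$ is the development of the simple complex of groups $(G_\sigma)$ over the contractible complex $|\cQ|$. By \cite[II.12.20, II.12.21]{BrH}, it is connected and
\begin{equation}\label{eq:coset}
\pi_1(|\cC|)\cong\Gamma_0.
\end{equation}
We also regard $\cC$ as a finite topological space, whose open sets are the downward closed subsets. Let $\kappa\colon|\cC|\to\cC$ send a point to the least element of the chain which supports it. By McCord's theorem \cite{McCord}, $\kappa$ is a weak homotopy equivalence. So it is enough to factor $\kappa$ through the Berkovich space of a smooth projective surface.

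\subsection{Lang torsors}

Let $\Fr$ raise the entries of a matrix to the $r$-th power. Let $\bH\subseteq\bG$ be a connected closed subgroup over $\F_p$, and let $\Phi=(\Phi_1,\dots,\Phi_N)$ be a point of $\bH^N$ with values in an $\F_p$-scheme. Consider the equations
\begin{equation}\label{eq:Lang}
u_i=\Fr(u_{i-1})\,\Phi_i\qquad(i\in\Z/N),\qquad u\in\bH^N.
\end{equation}
By Lang's theorem for $\bH^N$, they define a finite \'etale torsor under $\bH(\F_q)$, where $h$ acts by $u_i\mapsto\Fr^i(h)u_i$. We call it the \emph{Lang torsor} of $\Phi$.

\begin{lemma}\label{lem:curves}
There is an integer $d$, independent of $r$, and for every $r$ there are morphisms $\varphi_i\colon\bA^1\to\bG_i$ over $k$, with the following properties.
\begin{enumerate}
\item[(a)] $\varphi_i(0)=1$, and the entries of $\varphi_i$ and $\varphi_i^{-1}$ have degree at most $d$.
\item[(b)] For $\sigma\in\cQ$, let $L_\sigma\to\bA^\sigma$ be the Lang torsor for $\bG_\sigma$ with $\Phi_i=\varphi_i(x_i)$ for $i\in\sigma$ and $\Phi_i=1$ otherwise. Then $L_\sigma$ is geometrically connected.
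\end{enumerate}
\end{lemma}

\begin{proof}
Let $U_1,\dots,U_l\colon\bG_a\to\bG_i$ be the given additive subgroups. Consider the Lang torsor over $\bA^l_k$ with $\Phi_i=U_1(y_1)\cdots U_l(y_l)$ and the other entries equal to $1$. Take as base point the solution $u=1$ over the origin. Over the $j$-th axis, the solutions with entries in $U_j$ form the connected curve $u_i-u_i^q=y_j$. So the stabilizer of the component through the base point contains $U_j(\F_q)$ for every $j$. It is therefore all of $G_i$, and the torsor is connected.

Pull this torsor back along $\bA^l\times\bA^1\to\bA^l$, $(\alpha,x)\mapsto x\alpha$. The result is connected, since its restriction to $x=1$ is. Its generic fibre over the $\alpha$-space is a smooth connected curve with a rational point, namely $x=0$, $u=1$, so it is geometrically connected. The same then holds for the fibre over a general $\alpha\in k^l$. Put $\varphi_i(x)=U_1(\alpha_1x)\cdots U_l(\alpha_lx)$. This gives (a), and (b) for $\sigma=\{i\}$.

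For $\sigma=\{i,j\}$, restriction to the two axes shows that the stabilizer of the component through the base point contains $G_i$ and $G_j$. So it is $G_{ij}$.
\end{proof}

From now on we assume that $r$ is so large that $\varepsilon:=2d/(r-1)\leq1/N$.

\subsection{A covering of the plane}

Choose linear forms $\ell_1,\dots,\ell_N$ on $\bP^2_k$, any three of which are independent. Let $X\subseteq\bP^2_K$ be the complement of their zero sets, and put
\[ x_i=t\,\ell_1\cdots\ell_N/\ell_i^N\in\cO(X). \]
The functions $a_i=v(\ell_i)-\min_jv(\ell_j)$ are continuous from $\bP^{2,\an}$ to $[0,\infty]$. At any point at most two of them are positive, since any three of the $\ell_i$ form a basis over $k$. On $X^{\an}$ we have
\begin{equation}\label{eq:valuation}
v(x_i)=1+\sum_ja_j-Na_i.
\end{equation}
For $\sigma\in\cQ$, define an open subset of $X^{\an}$ by
\[ W_\sigma=\Big\{\,v(x_l)>\varepsilon\cdot\max\big(\{0\}\cup\{-v(x_i):i\in\sigma\}\big)\ \text{ for all }l\notin\sigma\,\Big\}. \]
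Informally, $W_\sigma$ is the region where the coordinates outside $\sigma$ are negligible.

\begin{lemma}\label{lem:regions}
We have $W_\sigma\cap W_\tau=W_{\sigma\cap\tau}$. Every point of $\bP^{2,\an}$ has an open neighbourhood whose intersection with $X^{\an}$ lies in some $W_{ij}$.
\end{lemma}

\begin{proof}
The maximum in the definition increases with $\sigma$, which gives $W_\sigma\cap W_\tau\subseteq W_{\sigma\cap\tau}$. If $\sigma\subseteq\tau$, then on $W_\sigma$ the functions $v(x_i)$ with $i\in\tau\setminus\sigma$ are positive, so the maxima for $\sigma$ and $\tau$ agree. Hence $W_\sigma\subseteq W_\tau$, which gives the other inclusion.

The open sets $\{a_l<1/N\text{ for all }l\neq i,j\}$ cover $\bP^{2,\an}$. At a point of $X^{\an}$ in such a set, put $s=\sum_la_l$. By \eqref{eq:valuation}, we have $v(x_l)>s$ for $l\neq i,j$, while $-v(x_i)$ and $-v(x_j)$ are at most $Ns$. Since $\varepsilon N\leq1$, the point lies in $W_{ij}$.
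\end{proof}

Put $\bG_I=\bG$. For $\sigma\in\cQ\cup\{I\}$, let $Y_\sigma\to X$ be the Lang torsor for $\bG_\sigma$ with $\Phi_i=\varphi_i(x_i)$ for $i\in\sigma$ and $\Phi_i=1$ otherwise. For a matrix $g$ over a valued field, let $|g|$ be the largest absolute value of its entries, and write $g\equiv1$ if $|g-1|<1$.

\begin{lemma}\label{lem:comparison}
Let $\sigma\in\cQ$ and $\tau\in\cQ\cup\{I\}$ with $\sigma\subseteq\tau$. Over $W_\sigma$ there is a unique morphism $Y_\sigma^{\an}\to Y_\tau^{\an}$, $u\mapsto u'$, such that $u_i'u_i^{-1}\equiv1$ for all $i$ at every point. These morphisms are $G_\sigma$-equivariant and compatible with composition.
\end{lemma}

\begin{proof}
Two solutions $u'$ differ by an element of $G$, and the only element $g\in G$ with $g\equiv1$ is the identity. This gives uniqueness, and uniqueness implies the last sentence.

For existence, let $\Phi$ and $\Phi'$ be the tuples for $\sigma$ and $\tau$. Work at a point of $Y_\sigma^{\an}$ over $W_\sigma$, and put $\rho=\max(\{1\}\cup\{|x_i|:i\in\sigma\})$ and $\|g\|=\max(|g|,|g^{-1}|)$. By Lemma \ref{lem:curves}(a), $\|\Phi_i\|\leq\rho^d$. Equation \eqref{eq:Lang} gives $\|u_{i-1}\|^r\leq\|u_i\|\rho^d$ for all $i$, and hence
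\[ \|u_i\|\leq\rho^{d/(r-1)}. \]
Write $u_i'=b_iu_i$. The equations for $u'$ become
\[ b_i=\Fr(b_{i-1})\,w_i,\qquad w_i=u_i\Phi_i^{-1}\Phi_i'u_i^{-1}\in\bG_\tau. \]
We have $w_i=1$ unless $i\in\tau\setminus\sigma$. In that case $\Phi_i=1$ and $|\Phi_i'-1|\leq|x_i|$, so that
\[ |w_i-1|\leq\rho^{\varepsilon}|x_i|<1 \]
by the definition of $W_\sigma$.

On an affinoid domain, the numbers $|w_i-1|$ are therefore bounded by a constant $\theta<1$. Iterate the map $(b_i)\mapsto(\Fr(b_{i-1})w_i)$, starting from $b=1$. The iterates lie in $\bG_\tau^N$ and satisfy $|b_i-1|\leq\theta$. Since $|\Fr(g)-\Fr(g')|=|g-g'|^r$, they converge uniformly to a solution. These local solutions glue by uniqueness.
\end{proof}

Let $O_\sigma\subseteq Y_I^{\an}$ be the image of $Y_\sigma^{\an}|_{W_\sigma}$, and for $c=(\sigma,gG_\sigma)\in\cC$ put $O_c=gO_\sigma$. An equivariant map from a $G_\sigma$-torsor to a $G$-torsor is an open and closed immersion. So Lemma \ref{lem:comparison} gives:
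\begin{itemize}
\item the open sets $O_c$ of type $\sigma$ form a partition of the preimage of $W_\sigma$, and each is isomorphic to $Y_\sigma^{\an}|_{W_\sigma}$;
\item $O_c\subseteq O_{c'}$ whenever $c\leq c'$.
\end{itemize}

\subsection{Proof of Theorem \ref{thm:amalgam}}

Let $Y\to\bP^2_K$ be a projective resolution of the normalization of $\bP^2_K$ in $Y_I$ which is an isomorphism over the smooth surface $Y_I$ \cite{Lipman}.

\textbf{Step 1: a map $f\colon Y^{\an}\to\cC$.} Let $\overline O_c$ be the largest open subset of $Y^{\an}$ whose intersection with $Y_I^{\an}$ lies in $O_c$. If $U\subseteq Y^{\an}$ is a nonempty connected open set, then $U\cap Y_I^{\an}$ is nonempty and connected, because $Y$ is normal \cite[3.3.14]{Ber90}. So if $U\cap Y_I^{\an}$ lies over $W_\sigma$, then $U\subseteq\overline O_c$ for a unique $c$ of type $\sigma$.

By Lemma \ref{lem:regions}, it follows that the sets $\overline O_c$ cover $Y^{\an}$. It also follows that a point of $\overline O_c\cap\overline O_{c'}$, where $c$ and $c'$ have types $\sigma$ and $\tau$, lies in $\overline O_{c''}$ for some $c''\leq c,c'$ of type $\sigma\cap\tau$. So for each $y\in Y^{\an}$ there is a least element $f(y)\in\cC$ with $y\in\overline O_{f(y)}$. The preimage under $f$ of $\{c':c'\leq c\}$ is $\overline O_c$, so $f$ is continuous.

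\textbf{Step 2: a copy of $|\cQ|$ in $X^{\an}$.} For distinct $i,j,l$, put $\xi=\ell_i/\ell_l$ and $\eta=\ell_j/\ell_l$. The monomial valuations with $v(\xi)=a_i\geq0$ and $v(\eta)=a_j\geq0$ form a quadrant in $X^{\an}$, which does not depend on $l$ and on which the other functions $a_*$ vanish. These quadrants glue along their axes to the usual skeleton of the line arrangement. Let $T$ be the part of the skeleton on which all $v(x_*)$ are nonnegative. By \eqref{eq:valuation}, it meets the above quadrant in the quadrilateral with vertices
\[ z_\varnothing=(0,0),\quad z_i=\Big(\frac1{N-1},0\Big),\quad z_{ij}=\Big(\frac1{N-2},\frac1{N-2}\Big),\quad z_j=\Big(0,\frac1{N-1}\Big). \]
Cutting along the diagonals $[z_\varnothing,z_{ij}]$ identifies $T$ with $|\cQ|$. For $z\in T$, the least $\sigma$ with $z\in W_\sigma$ is $\sigma(z)=\{i:v(x_i)=0\}$. This is also the least element of the chain which supports $z$.

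\textbf{Step 3: $Y_{\sigma(z)}^{\an}$ has exactly one point over $z\in T$.} This is clear if $\sigma(z)=\varnothing$. In general, the $x_i$ are integral at $z$, so the torsor extends to a finite \'etale covering of the valuation ring of the completed residue field of $z$. It is therefore enough to show that $L_{\sigma(z)}$ remains connected after pullback, along the reductions $\tilde x_i$, to the residue field $E$ of this valuation ring. Let $\widetilde K$ be the residue field of $K$. When $a_i,a_j>0$, we have
\[ x_i=t\,\xi^{1-N}\eta\cdot\lambda,\qquad x_j=t\,\xi\eta^{1-N}\cdot\lambda, \]
where $\lambda$ is a unit at $z$ whose reduction lies in $k^\times$.

Suppose that $z$ lies in the open edge $(z_i,z_{ij})$. Then $z$ is a monomial point for the torus coordinates $t\xi^{1-N}\eta$ and $\xi$, and the first of them is a unit. Hence $\tilde x_i$ is transcendental over $\widetilde K$, and $E$ is purely transcendental over $\widetilde K(\tilde x_i)$. We conclude by Lemma \ref{lem:curves}(b). The case $z=z_i$ follows by passing to the limit. Indeed, the finite \'etale map $Y_i^{\an}\to X^{\an}$ is open with Hausdorff source, so the points with two or more preimages form an open set.

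Suppose that $z=z_{ij}$. Then $E=\widetilde K(\tilde\xi,\tilde\eta)$, where $\tilde\xi$ and $\tilde\eta$ are the reductions of $\xi$ and $\eta$ divided by $t^{1/(N-2)}$. The extension $E/\widetilde K(\tilde x_i,\tilde x_j)$ comes from an isogeny of tori of degree $N(N-2)$. So its separable part is Galois of degree prime to $p$. But $G_{ij}$ is generated by elements of order $p$, and has no nontrivial quotient of order prime to $p$. Hence $L_{ij}$ remains connected over $E$.

\textbf{Step 4: conclusion.} Let $\widetilde T\subseteq Y_I^{\an}$ be the preimage of $T$, which is compact. Let $y\in\widetilde T$ lie over the point $z\in|\cQ|$ with barycentric coordinates $(\lambda_\sigma)$. If $\lambda_\sigma>0$, then $z\in W_\sigma$, so there is a unique $c_\sigma(y)$ of type $\sigma$ with $y\in O_{c_\sigma(y)}$. It is locally constant in $y$. Hence
\[ h\colon\widetilde T\to|\cC|,\qquad h(y)=\sum_\sigma\lambda_\sigma\,c_\sigma(y) \]
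is continuous, and $\kappa\circ h=f|_{\widetilde T}$. By Step 3, the fibres of both $\widetilde T$ and $|\cC|$ over $z$ are identified with $G/G_{\sigma(z)}$, compatibly with $h$. So $h$ is a continuous bijection from a compact space to a Hausdorff space, hence a homeomorphism.

In particular, $\widetilde T$ is connected. It contains a whole fibre of $Y_I^{\an}\to X^{\an}$, so $Y$ is connected. The composite
\[ |\cC|\xrightarrow{\ h^{-1}\ }Y^{\an}\xrightarrow{\ f\ }\cC \]
is the weak homotopy equivalence $\kappa$. By \eqref{eq:coset}, $\Gamma_0$ is a retract of $\ptop(Y)$. \qed

\subsection{Proof of Theorem \ref{thm:universal}}\label{sec:universal}

By Baumslag--Dyer--Miller \cite{BDM} and Higman's embedding theorem, there is a finitely presented acyclic group $H$ which contains every finitely presented group. We only use that $H_1(H,\Z)=H_2(H,\Z)=0$, so that $H$ is perfect and all its central extensions split. By Theorem \ref{thm:amalgam}, it suffices to embed $H$ in a group $\Gamma_0$ as in Set-up \ref{setup:charp}.

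\begin{construction}
Let $\Delta_0$ be a finite connected simplicial complex with fundamental group $H$. After subdividing, we may assume that every edge loop of length at most $5$ is null-homotopic. Fix a vertex $o$, and attach to it three new edges with free ends $a$, $b$ and $*$. Call the result $\Delta$, and let $\Delta'\subseteq\Delta$ be the union of $\Delta_0$ and the edges to $a$ and $b$.

For a set $A$ of vertices of $\Delta$, put $\bG_A=\SL(\F_p^A\otimes\F_p^2)$, equipped with its elementary subgroups. Let $\bG$ be this group for the set of all vertices. A \emph{block} is a set of two or three vertices which spans a connected subgraph. We take $I$ to be the set of blocks. For two blocks $A,A'$, we put $\bG_{\{A,A'\}}=\bG_{A\cup A'}$ if they meet, and $\bG_{\{A,A'\}}=\bG_A\times\bG_{A'}$ if they do not. The conditions of Set-up \ref{setup:charp} follow from the usual commutator formulas for elementary matrices.
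\end{construction}

For an edge $e$, the transposition of its ends, tensored with the identity of $\F_q^2$, has determinant one. Let $s_e\in\Gamma$ be its image. The same element is obtained from any block containing $e$. So a relation between transpositions holds in $\Gamma$ whenever there are two blocks such that each edge involved lies in one of them. In particular, $s_e^2=1$ and:
\begin{enumerate}
\item[(R1)] $s_e$ and $s_f$ commute if $e$ and $f$ are disjoint;
\item[(R2)] $s_es_fs_e=s_fs_es_f$ if $e$ and $f$ are adjacent, and this equals $s_g$ if $e,f,g$ bound a triangle;
\item[(R3)] $s_g$ commutes with $s_es_fs_e$ if $e,f,g$ are distinct edges with a common vertex.
\end{enumerate}

Let $\widetilde\Delta$ be the universal covering of $\Delta$. If $A$ is a block or a union of two blocks which meet, then the graph spanned by $A$ has at most five vertices, so its preimage in $\widetilde\Delta$ is a disjoint union of copies of it. Letting $\bG_A(\F_q)$ act on all these copies at once, we obtain compatible actions on the vector space with basis $\{\text{vertices of }\widetilde\Delta\}\times\{1,2\}$. Hence $\Gamma$ acts on this space, and $s_e$ acts by exchanging the two ends of every lift of $e$.

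Let $\Sigma\subseteq\Gamma$ be generated by the $s_e$ for the edges $e$ of $\Delta'$. It acts on the vertices of the preimage $\widetilde\Delta'$ of $\Delta'$, which is the universal covering of $\Delta'$. Let $\overline\Sigma$ be the resulting group of permutations.

\begin{lemma}\label{lem:central}
The kernel of $\Sigma\to\overline\Sigma$ is central in $\Sigma$.
\end{lemma}

\begin{proof}
Let $s_*$ correspond to the edge $\{o,*\}$. All other edges in this proof belong to $\Delta'$. For an edge path $w=e_1\cdots e_l$ from $o$ to a vertex $u$, put
\[ \theta_w=s_{e_l}\cdots s_{e_1}\,s_*\,s_{e_1}\cdots s_{e_l}. \]
We claim that:
\begin{enumerate}
\item[(1)] $\theta_w$ commutes with $s_f$ if $u\notin f$;
\item[(2)] $\theta_w$ commutes with $s_fs_gs_f$ if $f\neq g$ both contain $u$;
\item[(3)] $(\theta_ws_f)^3=1$ if $u\in f$.
\end{enumerate}
For the empty path these are (R1), (R3) and (R2). Assume them for $\theta=\theta_w$. Let $e=\{u,u'\}$ and $\theta'=\theta_{we}=s_e\theta s_e$. Note that $e$ is the only edge containing both $u$ and $u'$.

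For (1), let $u'\notin f$. If $u\notin f$, then $s_f$ commutes with $s_e$ and $\theta$. If $u\in f$, then $s_es_fs_e$ commutes with $\theta$ by (2). In both cases $s_f$ commutes with $\theta'$.

For (2), let $f\neq g$ contain $u'$. If neither is $e$, then $s_fs_gs_f$ commutes with $\theta$ by (1) and with $s_e$ by (R3). Otherwise we may assume by (R2) that $f=e$, and the assertion says that $s_g$ commutes with $\theta$, which is (1).

For (3), let $u'\in f$. If $f=e$, the pair $(\theta',s_f)$ is conjugate to $(\theta,s_e)$. If $f\neq e$, it is conjugate by $s_e$ to $(\theta,s_fs_es_f)$, and then by $s_f$ to $(\theta,s_e)$, using (R2) and (1). This proves the claim.

Next, $\theta_w$ depends only on the homotopy class of $w$. Backtracking does not change it. If $e=\{u,u'\}$, $f=\{u',u''\}$ and $g=\{u,u''\}$ bound a triangle, then $s_fs_e=s_gs_f$ by (R2), so $\theta_{wef}=\theta_{wg}$ by (1). Fixing a lift $x_o$ of $o$, we thus obtain an element $\theta_x$ for every vertex $x$ of $\widetilde\Delta'$. By (1) and the definition, $s\theta_xs^{-1}=\theta_{s(x)}$ for the generators $s$ of $\Sigma$, hence for all $s\in\Sigma$. So the kernel of $\Sigma\to\overline\Sigma$ commutes with every $\theta_x$. If $x,x'$ are the ends of a lift of $e$, then (3) gives $s_e=\theta_x\theta_{x'}\theta_x$. Therefore the kernel commutes with every $s_e$.
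\end{proof}

\begin{lemma}\label{lem:translations}
The group $\overline\Sigma$ contains the copy $H'$ of $H$ which acts on the orbit $Hx_o$ by right translations and fixes all other vertices.
\end{lemma}

\begin{proof}
For vertices $x,y$ in different $H$-orbits, let $\tau(x,y)$ be the involution which exchanges $hx$ and $hy$ for all $h\in H$. Let $x_a$ be the lift of $a$ adjacent to $x_o$, so that $\tau(x_a,x_o)\in\overline\Sigma$. Conjugating it by the elements $s_e$ along a loop in $\Delta_0$, we find that $\tau(x_a,hx_o)\in\overline\Sigma$ for every $h\in H$. The product $\alpha_h=\tau(x_a,hx_o)\tau(x_a,x_o)$ acts on $Hx_o$ by $gx_o\mapsto ghx_o$, and fixes all vertices which do not lie over $o$ or $a$. Define $\beta_h$ in the same way using $b$. The commutator $[\alpha_h,\beta_{h'}]$ fixes all vertices outside $Hx_o$, and acts on $Hx_o$ as the commutator of two right translations. Since $H$ is perfect, these commutators generate $H'$.
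\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:universal}]
By Lemmas \ref{lem:central} and \ref{lem:translations}, the preimage of $H'$ in $\Sigma$ is a central extension of $H$. It splits, so we obtain an embedding $H\hookrightarrow\Sigma$ lifting $H'$. On $\Sigma$, the homomorphism $\Gamma\to G$ is given by the induced permutation of the $H$-orbits of vertices, which is trivial on $H'$. Hence $H$ embeds in $\Gamma_0$, and by Theorem \ref{thm:amalgam} it embeds in $\ptop(Y)$. The last sentence of the theorem follows, because there are finitely presented groups which are not residually finite and finitely presented groups with unsolvable word problem.
\end{proof}

\end{document}
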